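# Energy Barriers for Flux Lines Have No Logarithmic Correction

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the energy barriers of an elastic line in a short-range Gaussian random potential have exactly the order of the standard deviation of its minimal energy. This holds both for the barrier between two minimal configurations and for the deepest metastable state of the whole landscape. The result is valid in three dimensions, and in every dimension from two upward. No scaling hypothesis is assumed.

**Keywords:** Flux lines, directed polymers, energy barriers, metastability.

A flux line in a disordered superconductor creeps by activated jumps, so its mobility depends exponentially on the heights of the ridges between metastable states [1]. For a line of length $n$ these heights are expected to grow as $n^\psi$, and the fluctuations of the minimal energy as $n^\theta$. The customary assumption is that the two define a single energy scale [2].

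Mikheev, Drossel and Kardar [3] supported this assumption in two dimensions, and Drossel [4] did so in three. Their simulations and scaling arguments place the barrier between $n^\theta$ and $n^\theta$ times a power of $\ln n$. Drossel and Kardar [5] left open whether the logarithm is real. Later simulations were read as evidence for a logarithmic correction [6], and even for $\psi=1/2>\theta$ [7]. Rigorous work on related models concerns minimal energies [8–10]. It does not supply the power-law growth of the fluctuations that the barrier problem requires, which [8] lists as unknown above two dimensions.

Here we prove matching lower and upper bounds, so that the logarithm is absent. The necessary estimates on minimal energies are derived afterwards.

We use the elastic model of the line, with $d\ge1$ transverse directions. The physical case is $d=2$. Let $V_i$, $i\in\mathbb Z$, be independent copies of a centered stationary Gaussian field on $\mathbb R^d$, whose covariance is smooth, compactly supported and not zero. A path $\gamma_t,\dots,\gamma_u\in\mathbb R^d$ has energy

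$$H(\gamma)=\sum_{i=t+1}^{u}\Big[\tfrac12|\gamma_i-\gamma_{i-1}|^2+V_i(\gamma_i)\Big].$$

The fields grow sublinearly, so the minimal energy $E(t,x;u,y)$ of paths from $(t,x)$ to $(u,y)$ is attained.

Disorder averages are written $\langle\cdot\rangle$. By subadditivity, $\langle E(0,0;n,0)\rangle/n$ converges to its infimum $g$. Summing exponential moments over sequences of unit cubes shows that $g$ is finite. Define the *gain*

$$W(t,x;u,y)=g(u-t)+\frac{|x-y|^2}{2(u-t)}-E(t,x;u,y).\tag{1}$$

Write $W_n(x,y)=W(0,x;n,y)$ and $W_n=W_n(0,0)$, with $W_0=0$. Then $\langle W_n\rangle\le0$ and $\langle W_n\rangle/n\to0$. Let $\sigma_n$ be the standard deviation of $W_n$, and put $w_n=\sqrt{n\sigma_n}$. These play the roles of $n^\theta$ and of the transverse length $n^\zeta$.

Gains over disjoint time intervals are independent. Translating $V_i$ by an affine function of $i$ shows that $W_n(x,y)$ is stationary in $(x,y)\in\mathbb R^{2d}$. This is the familiar tilt symmetry [10]. If $t<u<v$, and $(u,z)$ lies at transverse distance $\Delta$ from the chord joining $(t,x)$ to $(v,y)$, then

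$$W(t,x;v,y)\ge W(t,x;u,z)+W(u,z;v,y)-\frac{(v-t)\Delta^2}{2(u-t)(v-u)}.\tag{2}$$

Equality holds when $(u,z)$ is on a minimal path. The coefficient of $\Delta^2$ is at least $2/(v-t)$.

Unless otherwise indicated, positive constants $c,C$ depend only on $d$ and the covariance.

**Proposition 1.** *There is $\alpha>0$ such that the following hold for $1\le m\le n$ and $s\ge1$.*

*(a) $c(n/m)^\alpha\le\sigma_n/\sigma_m\le C(n/m)^{2/3}$.*

*(b) There is a random $Z\ge0$, with $P(Z>s)\le Ce^{-cs}$, such that for all $x,y$*

$$|W_m(x,y)|\le\sigma_n\big[Z+C\ln\big(1+(|x|+|y|)/w_n\big)\big].$$

*(c) $P(W_n\ge s\sigma_n)\ge ce^{-Cs^2}$.*

As in [4], the line is attached at $\gamma_0=0$ and its other end may move. A *route* is a continuous curve in the configuration space $(\mathbb R^d)^n$. The barrier between two configurations is

$$B(\gamma,\gamma')=\inf_{\text{routes from }\gamma\text{ to }\gamma'}\ \max_{\text{route}}H\;-\;\max\{H(\gamma),H(\gamma')\}.$$

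Since we subtract the larger energy, a mere energy difference does not count as a barrier. Let $\gamma^x$ be a minimal path to $(n,x)$. Let $B_n$ be the supremum of $B$ over all pairs of configurations. It is the depth of the deepest metastable state.

**Theorem.** *The following hold for every $d\ge1$.*

*(i) For all $R,\delta>0$ there are $\varepsilon>0$ and $m_0$ such that*

$$P\big(B(\gamma^x,\gamma^{x'})\ge\varepsilon\sigma_m\big)\ge1-\delta$$

*whenever $m_0\le m\le n$, $\ |x|,|x'|\le Rw_n$ and $|x-x'|\ge w_m$.*

*(ii) For all $n,s\ge1$, $\ P(B_n>s\sigma_n)\le Ce^{-cs}$.*

*Consequently, for $|x|=w_n$, both $B(\gamma^0,\gamma^x)/\sigma_n$ and $B_n/\sigma_n$ are tight in $(0,\infty)$ as $n\to\infty$. For large $n$,*

$$c\,\sigma_n\le\langle B(\gamma^0,\gamma^x)\rangle\le\langle B_n\rangle\le C\sigma_n .$$

In [4] the barrier is measured from the initial energy. By Proposition 1(b), this adds to $B(\gamma^0,\gamma^x)$ a nonnegative term of order at most $\sigma_n$, so the conclusion is the same.

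Two consequences of Proposition 1 prepare the proof. Starting from $[0,n]$, bisect repeatedly at integer midpoints, leaving unit intervals undivided. This gives partitions of levels $k=0,\dots,k_*=\lceil\log_2n\rceil$. Level $k$ has at most $2^k$ intervals, with lengths between $2^{-k-1}n$ and $2^{1-k}n$.

Let $\mathcal G_n(s)$ be the event that, for every $k$, the gain across every level-$k$ interval $I$ obeys

$$|W_I(x,y)|\le2^{-\alpha k/2}\sigma_n\big[s+C\ln\big(1+(|x|+|y|)/w_n\big)\big]\quad\text{for all }x,y.\tag{3}$$

Put $s_R=s+\ln R$. Call $R\ge2$ *admissible* if $R^2\ge C_1s_R$, where $C_1$ is a large constant.

**Lemma 2.** *We have $P(\mathcal G_n(s))\ge1-Ce^{-cs}$. On this event, for admissible $R$, a minimal path over a level-$k$ interval with ends within $2Rw_n$ of the axis stays within $\delta_k=C2^{-k/2}\sqrt{s_R}\,w_n$ of its chord.*

*Proof.* Apply (b) to each interval at its own length, and call the resulting variable $Z_I$. By (a), inequality (3) holds if $Z_I\le c2^{\alpha k/2}s-C(k+1)$. A union bound gives the probability.

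Suppose the ends of a minimal level-$l$ piece are within $3Rw_n$. By (2), the deviation $\Delta$ of its bisection point satisfies

$$(\Delta/w_n)^2\le C2^{-l}[s_R+\ln(1+\Delta/w_n)].$$

Hence $\Delta\le C2^{-l/2}\sqrt{s_R}\,w_n$. Sum over $l\ge k$. The sum is less than $Rw_n$ for large $C_1$, so the assumption on the ends persists at each level. ∎

The next lemma adapts Newman's method of summing changes of direction over scales [11].

**Lemma 3.** *For $L\le u$ and $|x|\le Rw_u$ there is a random $Z'\ge0$, with $\langle Z'\rangle\le C(1+R)$, such that*

$$E(0,0;u,x)-E(0,0;u,x+y)\le Z'\sigma_L(1+|y|^2/w_L^2)\quad\text{for all }y.$$

*Proof.* Tilting reduces the claim to $x=0$, with an error $|x||y|/u\le CR\sigma_L|y|/w_L$.

Let $G_L$ be the supremum of the left side over $|y|\le w_L$. It suffices to prove $\langle G_L\rangle\le C\sigma_L$ for every $L$, because (a) then allows the choice $Z'=C\sum_{i\ge0}4^{-i}G_{4^iL}/\sigma_L$. For $L\ge u$ the bound follows from (b).

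For $L<u$, set $L_i=\min(2^iL,u)$, stopping at the first index $I$ with $L_I=u$. Let $\gamma$ be minimal with endpoint $|y|\le w_L$, and put $e_i=|\gamma_{u-L_i}-y|/w_{L_i}$. Apply (2) and (b) at the times $u-L_{i+1}$, $u-L_i$, $u$. The deviation from the chord is

$$\Delta_i\le Cw_{L_i}(Z_i+1+e_i+e_{i+1})^{1/2},$$

where $Z_i$ does not depend on $y$ and $\langle Z_i\rangle\le C$. The mean slopes over the last $L_i$ and the last $L_{i+1}$ steps differ by $\Delta_i/L_i$. Summing and using (a),

$$e_i\le C+C\sum_{i\le j<I}2^{-(j-i)/6}(Z_j+1+e_j+e_{j+1})^{1/2}.$$

Put $e_*=\max_i2^{-i/12}(1+e_i)$ and $Z_*=\sum_i2^{-i/12}Z_i$. Then $e_*\le C+C(Z_*+e_*)^{1/2}$, so $|\gamma_{u-L}|\le C(1+Z_*)w_L$.

Now replace the last $L$ steps by a minimal path to $(u,0)$. The elastic term in (1) increases by at most $|\gamma_{u-L}||y|/L$, and (b) bounds the two gains. Thus $G_L\le C(1+Z_*)\sigma_L$. ∎

**We first prove the lower bound.** For $d\ge2$ the endpoint can go around obstacles, so we must enclose it by an entire sphere of high minimal energies. A favorable region just behind the endpoint produces such a sphere.

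We choose a large $s$, then a large integer $\lambda$. For an integer $\ell$ put $L=\lambda\ell$ and $u=n-2\ell$, assuming $L\le n/2$. For the moment, measure positions from $x$ in units of $w_L$, and energies in units of $\sigma_L$. A displacement $z$ over time $\ell$ then has elastic cost $\lambda|z|^2/2$.

Let $W'$ and $W''$ be the gains across $(u,u+\ell]$ and $(u+\ell,n]$. Consider three events, which depend on successive time intervals:

- $\mathcal A$: the minimal energy to $(u,z')$ is at least that to $(u,0)$ minus $s(1+|z'|^2)$, for all $z'$.
- $\mathcal T$: $W'(0,0)\ge10s$; $\ |W'(z',z)|\le2\lambda^{3/4}(1+|z'|+|z|)$ for all $z',z$; and $W'(z',z)\le s$ whenever $z',z$ are within $1/4$ of a common point of the unit sphere.
- $\mathcal F$: $|W''(z,y)|\le s(1+|z|+|y|)$ for all $z,y$.

By Lemma 3 and (b), $\mathcal A$ and $\mathcal F$ each have probability at least $1-\delta$ once $s=s(R,\delta)$ is large.

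Suppose all three occur. Take as reference the minimal energy to $(u,0)$ plus the linear term for $2\ell$ steps. The minimal energy to $(n,0)$ is at least $9s$ below the reference. Consider a path through $(u,z')$ and $(u+\ell,z)$ to $(n,y)$ with $|y|=1$, and put $D=\max(|z-z'|,|y-z|)$.

- If $D\le1/8$, the path is at most $3s+s+4s=8s$ below the reference.
- If $D>1/8$, it is at most $C(s+\lambda^{3/4})D^2-\lambda D^2/2<0$ below it.

In the original units, therefore,

$$\min_{|y-x|=w_L}E(0,0;n,y)\ge E(0,0;n,x)+\sigma_L.\tag{4}$$

To estimate $P(\mathcal T)$, return to the rescaled units and put $\nu=\sigma_L/\sigma_\ell$. By (a), $1\le\nu\le C\lambda^{2/3}$. Let $\mathcal G$ be the event $\mathcal G_\ell(\lambda^{3/4}\nu)$, translated to the slab $(u,u+\ell]$ and centered at $x$. It implies the second condition of $\mathcal T$. By Lemma 2 with radius parameter $w_L/w_\ell=\sqrt{\lambda\nu}$, it also keeps minimal paths with ends in the ball of radius $2$ within $C\lambda^{-1/8}\le1/4$ of their chords.

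Let $\mathcal L$ be the event that $W'(0,0)\ge10s$ when only paths in the ball of radius $1/4$ are allowed. By (c),

$$P(\mathcal L)\ge ce^{-Cs^2\nu^2}-P(\mathcal G^c),\qquad P(\mathcal G^c)\le Ce^{-c\lambda^{3/4}\nu}.$$

The subtracted term is negligible for large $\lambda$, since $\nu\le C\lambda^{2/3}$.

Let $\mathcal O$ be the third condition of $\mathcal T$ when only paths outside the open ball of radius $1/2$ are allowed. By (b), $P(\mathcal O)\ge1/2$. The events $\mathcal L$ and $\mathcal O$ are independent once $w_L/4$ exceeds the range of the covariance. Since $\mathcal L\cap\mathcal O\cap\mathcal G\subset\mathcal T$, we obtain $P(\mathcal T)\ge\pi_0(s,\lambda)>0$ for all large $\ell$.

Now try the scales $\ell_j=2^{J-j}\lfloor m/(\lambda^22^J)\rfloor$ for $j=1,\dots,J$, where $J$ is even and $(1-\pi_0)^{J/2}\le\delta$. Their slabs $(n-2\ell_j,n-\ell_j]$ are disjoint and occur in this order.

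By Markov's inequality, at least half of the events $\mathcal A_j$ occur, except with probability $2\delta$. Each $\mathcal T_j$ is independent of everything before its slab. Hence some $\mathcal A_j\cap\mathcal T_j$ occurs, except with probability $3\delta$. The event that $j$ is the first such index is independent of $\mathcal F_j$. So (4) holds for some $L=\lambda\ell_j$ with probability at least $1-4\delta$.

By (a), all these scales satisfy $w_L<w_m$ and $\sigma_L\ge\varepsilon\sigma_m$, with $\varepsilon=\varepsilon(R,\delta)$. On any route from $\gamma^x$ to $\gamma^{x'}$ the endpoint crosses the sphere in (4). Applying the same argument at $x'$, and renaming $\delta$, proves (i). ∎

**We turn to the upper bound.** We use the recursive bisection of [3–5]. The logarithm there arises from maximizing over all intermediate configurations at once. We instead maximize separately at each level, by means of (3).

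Work on $\mathcal G_n(s)$ with $R$ admissible. Put

$$D_k=Cs_R2^{-\alpha k/2}\sigma_n,\qquad b_k=4\sum_{l>k}D_l,\qquad \rho_0=Rw_n+2\delta_0,\qquad\rho_{k+1}=\rho_k+3\delta_k.$$

For large $C_1$ all $\rho_k$ are at most $2Rw_n$. Within that radius $D_k$ bounds the absolute value of every level-$k$ gain. We establish two moves.

- *Relaxation at level $k$.* A path over a level-$k$ interval that lies within radius $\rho_k$ can be joined, with its ends fixed, to any minimal path with those ends. The barrier is at most $b_k$.
- *Sliding at level $k$.* Suppose two adjacent level-$k$ intervals carry minimal paths. Their common vertex can be moved from $z$ to $z'$, finishing with any prescribed minimal pieces, if all the vertices involved lie within $\rho_k-2\delta_k$. The barrier is at most $b_{k-1}$. The same holds for the free end.

Relaxation at level $k$ implies sliding at level $k$. Move the vertex along $[z,z']$ in small steps, and after each step relax the two pieces in turn. Lemma 2 keeps them within $\rho_k$. By uniform continuity, the cost of a step tends to zero with its size. The energy with minimal pieces differs from a convex function of the vertex by at most $2D_k$. On the segment it therefore exceeds its larger end value by at most $4D_k$. The barrier is at most $4D_k+b_k=b_{k-1}$.

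Relaxation is trivial on unit intervals. At level $k$, relax the two halves, then slide their common vertex to the corresponding point of the target path. That point lies within $\rho_k+\delta_k\le\rho_{k+1}-2\delta_{k+1}$. Downward induction on $k$ now gives both moves.

Let $\gamma^\circ$ be a global minimizer. By (3), its endpoint is within $C\sqrt s\,w_n\le Rw_n$. Relaxing at level $0$ and sliding the free end gives

$$B(\gamma,\gamma^\circ)\le Cs_R\sigma_n\qquad\text{if }\max_i|\gamma_i|\le Rw_n.\tag{5}$$

It remains to remove the dependence on $R$. Except with probability $Ce^{-cs}$, we have $|\nabla V_i(x)|\le sn+C\ln(1+|x|)$ for all $x$ and $1\le i\le n$. A critical point of $H$ satisfies $\max|\gamma_i|\le n^2\max|\nabla V_i(\gamma_i)|$, so it lies within $Csn^3w_n$. Gradient descent brings any configuration arbitrarily close to a critical point. It is thus enough to treat $R\le Csn^3$.

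If $R\le C_2s$, with $C_2$ a large constant, (5) suffices. Otherwise take $k=\min(k_*,\lceil\frac13\log_2R\rceil)$, for which $b_{k-1}\le Cs\sigma_n$. Relax the level-$k$ pieces one after another. If all vertices are within $Rw_n/4$, the new path lies within $Rw_n/2$ and has no higher energy. We then repeat the argument with $R/2$.

If some vertex is farther out, some chord has slope at least $Rw_n/(4n)$. Append a zero slope after the free end. Two consecutive slopes must then differ by at least $2^{-k}Rw_n/(4n)$. Slide the vertex between them to the position that minimizes the elastic energy of the chords. The energy falls by at least

$$c\,8^{-k}R^2\sigma_n-4D_k\ge(cR-Cs_R)\sigma_n.$$

For large $C_2$ this exceeds the barrier (5) at radius $2R$, so the rest of the route to $\gamma^\circ$ stays below the initial energy.

Hence $B(\gamma,\gamma^\circ)\le Cs\sigma_n$ for every $\gamma$. Joining any two configurations through $\gamma^\circ$ proves (ii). ∎

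**We must still prove Proposition 1.** Its main content is that fluctuations grow at every scale. We will show that, if they stopped growing, partial energies along a nearly minimal path would stay in a narrow strip. This will be incompatible with the ease of raising the gain of any one segment.

**Lemma 4.** *Fix $m,x,y$ and $\kappa>0$. Take finitely many pairs $(x_a,y_a)$ with weights $c_a\ge0$, including $(x,y)$ with weight $1$. Set*

$$\pi=\Big(\sum_ac_ae^{\kappa[W_m(x_a,y_a)-W_m(x,y)]}\Big)^{-1}.$$

*Then $v\mapsto\langle\pi\,1\{W_m(x,y)\ge v\}\rangle$ is log-concave. In particular, so is $P(W_m\ge v)$.*

*Proof.* For a path $h$ from $(0,x)$ to $(m,y)$, let $F(h)$ be (1) with $H(h)$ in place of $E$. Let $\pi_h\le1$ be $\pi$ with $F(h)$ in place of the subtracted term $W_m(x,y)$. Consider

$$I_\beta(v)=\int dh\,\Big\langle\frac{\pi_h\,1\{F(h)\ge v\}}{\int e^{-\beta[H(h+\eta)-H(h)]}\,d\eta}\Big\rangle,$$

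where $\eta$ vanishes at both ends. For fixed $h$, the fields $\tilde V_i=V_i(h_i+\cdot)$ have the original law.

In the variables $(\tilde V,h)$ the function $F(h)$ is concave. For each $\eta$, whether or not it vanishes at the ends, $H(h+\eta)-H(h)$ is affine, because the quadratic term in $h$ cancels. Each $W_m(x_a,y_a)-F(h)$ is thus a supremum of affine functions.

Sums and integrals of log-convex functions are log-convex, so the integrand is log-concave in $(\tilde V,h,v)$. Integrating out Lebesgue or Gaussian variables preserves log-concavity, also for infinite-dimensional Gaussian measures [12]. Hence $I_\beta$ is log-concave. As $\beta\to\infty$ it converges to the stated function at each continuity point. Left continuity covers the remaining points. ∎

We draw two consequences. The gain $W_m$ is a convex function of the Gaussian fields. By Ehrhard's inequality [13] it has the law of $\varphi(\xi)$, where $\xi$ is standard normal and $\varphi$ is convex and nondecreasing. In particular $\varphi(0)\le\langle W_m\rangle\le0$.

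For $z\ge1$ put $\tau=\varphi(z)-\varphi(0)$. Since $P(\xi>z)\le\frac12e^{-z^2/2}$, Lemma 4 gives $P(W_m-\varphi(0)>v)\le e^{-z^2v/(2\tau)}$ for $v\ge\tau$. By convexity of $\varphi$, the lower tail is no heavier. Writing $\|\cdot\|_q$ for the $L^q$ norm, we get

$$\|W_m-\varphi(0)\|_q\le C(1+q/z^2)\,[\varphi(z)-\varphi(0)].\tag{6}$$

Taking $z=1$ shows that $\sigma_m$ is comparable to $\varphi(1)-\varphi(0)$. It follows that

$$\|W_m-\langle W_m\rangle\|_q\le Cq\sigma_m,\qquad P(W_m-\langle W_m\rangle\ge s\sigma_m)\ge ce^{-Cs^2}.\tag{7}$$

Second, suppose $P(U\ge v)=e^{-\Psi(v)}$, with $\Psi$ convex and finite at some $\Lambda>0$. If $f\ge0$ is bounded, Lipschitz and zero on $[\Lambda/2,\infty)$, then

$$\langle f'(U)\rangle\le\frac{2\Psi(\Lambda)}{\Lambda}\langle f(U)\rangle.\tag{8}$$

Indeed, $\Psi'$ is nonnegative and nondecreasing, so integration by parts gives $\int f'\Psi'e^{-\Psi}\le\int f\Psi'^2e^{-\Psi}$. On the support of $f$, convexity gives $\Psi'\le2\Psi(\Lambda)/\Lambda$.

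Choose a large constant $\Gamma\ge100$, and then a large integer $r$. Set

$$N=6^r,\qquad K=N^5,\qquad p=r^{3/2},\qquad A_j=\max_{m\le2K^j}\|W_m\|_p.$$

We may assume $(9K\Gamma)^{d/p}\le2$. The next lemma is a chaining estimate of the kind used in [8,9]. Its constants are independent of $\Gamma,r,q$.

**Lemma 5.** *Let $q\ge p$. Suppose $\|W_m\|_q\le\Gamma^{i-j}b$ for all $0\le i\le j$ and $m\le2K^i$. Then, for $m\le K^j$,*

$$O(m,\rho):=\Big\|\sup_{|x|,|y|\le\rho}|W_m(x,y)|\Big\|_q\le Cb\Big(1+\frac{\rho^2}{K^jb}\Big)^{d/q}.$$

*A minimal path from $(0,0)$ to $(m,0)$ satisfies $\|\gamma_u\|_q\le C\sqrt{mb}$ for each $u$.*

*Proof.* For $|x|,|y|\le\rho$ and $h\le m$, concatenation gives

$$W_m(x,y)\le W(-h,0;m+h,0)-W(-h,0;0,x)-W(m,y;m+h,0)+3\rho^2/h.\tag{9}$$

For $2h\le m$, passing through $(h,0)$ and $(m-h,0)$ gives a corresponding lower bound. Together they yield

$$O(m,\rho)\le\|W_{m+2h}\|_q+\|W_{m-2h}\|_q+4O(h,\rho)+3\rho^2/h.$$

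Put $a_i=\Gamma^{i-j}b$ and $U_i=\max_{m\le K^i}O(m,\sqrt{K^ia_i})$. Standard bounds for Gaussian suprema give $U_0\le Ca_0$, since $a_0\ge\|W_1\|_q\ge c\sqrt q$.

For $K^{i-1}<m\le K^i$, use $h=\lceil K^{i-1}/2\rceil$ and $\rho^2=K^{i-1}a_{i-1}$. At most $(9K\Gamma)^d$ pairs of such balls cover a pair of balls at the next radius. By stationarity, taking their maximum costs a factor at most $2$ in $L^q$. The same covering handles $m\le K^{i-1}$. Hence

$$U_i\le4a_i+8U_{i-1}+12a_{i-1},$$

and $U_j\le Cb$. One more covering proves the first assertion.

Summing over dyadic shells gives $|W_m(x,y)|\le Z[1+(|x|+|y|)/\sqrt{K^jb}\,]$ with $\|Z\|_q\le Cb$. By (2), $v=|\gamma_u|/\sqrt{mb}$ satisfies $2bv^2\le Z''(1+v)$, where $Z''$ is a sum of three such variables. Thus $v\le1+Z''/b$. ∎

The following deterministic lemma expresses the cost of confinement to a strip. Derivatives are taken from the right.

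**Lemma 6.** *For $Y\in\mathbb R^N$ put $S_k=Y_1+\dots+Y_k$. For every $\mu>0$ there are Lipschitz functions $\omega_i(Y)\ge0$ with $\sum_i\omega_i=1$, $\ \partial_i\omega_i\ge0$, and*

$$\sum_i\partial_i\omega_i\ge\frac\mu6\Big(r-48\mu\max_k|S_k|\Big).$$

*Proof.* Select an index in $r$ random steps, starting from $\{1,\dots,N\}$. Divide the current block into six equal consecutive blocks. Let $m_1,\dots,m_6$ be the maxima of $S$ on them, and put $X=(m_3-m_1)-(m_6-m_4)$. Enter block $a$ with probability

$$q_a=\tfrac16\big(1\pm\tfrac12\tanh\mu X\big),$$

with the plus sign for $a\le3$. Let $\omega_i$ be the probability of finishing at $i$.

Increasing $Y_i$ raises exactly those $S_k$ with $k\ge i$. So $\partial_iX\ge0$ for $i$ in the first three blocks, and $\partial_iX\le0$ for $i$ in the last three. It equals $1$ in block $2$ and $-1$ in block $5$. Every factor of $\omega_i$ is therefore nondecreasing in $Y_i$. Keeping only blocks $2$ and $5$, we find that $\sum_i\partial_i\omega_i$ is at least the mean, over the selection, of

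$$\frac\mu6\sum_{\rm steps}\operatorname{sech}^2\mu X\ge\frac\mu6\sum_{\rm steps}(1-\mu|X|).$$

Since $q_a\ge1/12$, the quantity $|X|$ is at most $24$ times the mean decrease of the block maximum at that step. These decreases telescope to at most $2\max|S_k|$. ∎

**Lemma 7.** *For suitable $\Gamma$ and $r$, we have $A_{j+1}\ge\Gamma A_j$ for every $j\ge0$.*

*Proof.* Suppose $j$ is the first failure, and write $A=A_j$. Then $A_i\le\Gamma^{i-j}A$ for $i\le j+1$, so Lemma 5 applies with $q=p$ at all these levels. Below, $o(1)$ refers to $r\to\infty$ at fixed $\Gamma$, uniformly in $j$. We use repeatedly that a variable exceeds $e$ times its $L^p$ norm with probability at most $e^{-p}$. This permits union bounds over $e^{O(r)}$ events.

*Step 1: there is $m\le2K^j$ such that*

$$P(W_m\ge cA)\ge e^{-p}.\tag{10}$$

For $j=0$ take $m=1$, since $W_1$ is Gaussian and $A\le C\sqrt p$.

For $j\ge1$ take $m$ with $\|W_m\|_p=A$. Necessarily $m>2K^{j-1}$. Put $h=\lceil K^{j-1}/2\rceil$ and $m'=m-2h$. Cut a minimal path from $(0,0)$ to $(Nm',0)$ into $N$ equal pieces. With probability $1-o(1)$ the cut points lie within $C\sqrt{K^{j+1}\Gamma A}$.

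Cover this ball by $e^{O(r)}$ balls of radius $\sqrt{K^{j-1}A/\Gamma}$. In each slab and each pair of balls, apply the tilted version of (9). Its first term is a copy of $W_m$, which exceeds $\varphi(r^{3/5})$ with probability at most $\exp(-r^{6/5}/2)$. Lemma 5 at level $j-1$ bounds the remaining terms. With probability $1-o(1)$, therefore,

$$-e\Gamma A\le W_{Nm'}\le N\big[\varphi(r^{3/5})+CA/\Gamma\big],$$

where $C$ does not depend on $\Gamma$.

Since $P(\xi\ge\sqrt p)\ge e^{-p}$, we have $\varphi(\sqrt p)-\varphi(0)\le CA$. Convexity and $r^{3/5}=o(\sqrt p)$ then give $\varphi(r^{3/5})-\varphi(0)=o(A)$. It follows that $|\varphi(0)|\le CA/\Gamma+o(A)$.

On the other hand, (6) gives $A\le|\varphi(0)|+C[\varphi(\sqrt p)-\varphi(0)]$. For large $\Gamma$, and then large $r$, we conclude that $\varphi(\sqrt p)\ge cA$. This proves (10). From now on $\Gamma$ is fixed, and constants may depend on it but not on $r$.

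Put $M=N^3m$, $\ T=NM\le K^{j+1}$ and $\Lambda=cN^3A$. Concatenating independent copies of (10),

$$P(W_M\ge\Lambda)\ge e^{-pN^3}.\tag{11}$$

*Step 2: a nearly minimal path has confined partial sums.* Let $G$ be the cubic grid of mesh $e^{-r^3}\sqrt{TA}$ through the origin, restricted to a ball of radius $C\sqrt{TA}$. Then $\ln|G|\le Cr^3$. For $z=(z_0,\dots,z_N)$ in $G$ with $z_0=z_N=0$, define

$$U_i(z)=W((i-1)M,z_{i-1};iM,z_i),\qquad Y_i=U_i-\frac{|z_i-z_{i-1}|^2}{2M},\qquad S_k=\sum_{i\le k}Y_i.$$

We claim that $\max_zS_N\ge W_T-A$ with probability $1-o(1)$. We modify a minimal path from $(0,0)$ to $(T,0)$. By Lemma 5, with probability $1-o(1)$ its positions at the $O(N)$ times used below lie within half the radius of $G$.

If $j>r$, take $2h=K^{j-r}\le M$. On each window $[iM-h,iM+h]$, $0<i<N$, reroute the path optimally through the grid point nearest the midpoint of the chord. By (2), the cost is bounded by three absolute gains and an elastic term. By Lemma 5 at level $j-r$, the supremum of each gain over the ball has $L^p$ norm at most $C(2/\Gamma)^rA$. The elastic term is at most $Ce^{-2r^3}K^{r+1}A$. The sum of these bounds over fewer than $6^r$ windows has mean $o(A)$.

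If $j\le r$, then $T\le e^{Cr^2}$. Also $1\le A\le e^{Cr^2}$, by $|\langle W_l\rangle|\le Cl$ and Gaussian concentration. Move each point $\gamma_{iM}$ to the nearest grid point. The mesh is at most $e^{-r^3/2}$, while the relevant derivatives of $H$ are at most $e^{Cr^2}$ with probability $1-o(1)$. The cost is again $o(A)$, which proves the claim.

Given the disorder, now choose $z$ with probability $\pi(z)\propto e^{\kappa S_N(z)}$, where $\kappa=N^2/A$. Averages include this choice. The deficit $\Delta=\max S_N-S_N(z)$ satisfies $\kappa\Delta\le-\ln\pi(z)$. Hence $\langle\Delta\rangle\le N\ln|G|/\kappa=o(A)$.

Let $D$ be the maximum of $|W(kM,x;lM,y)|$ over $0\le k<l\le N$ and $x,y\in G$. Lemma 5 gives $\|D\|_p\le CA$. By concatenation, $S_l-S_k\le D$. Since also $S_N\ge W_T-A-\Delta$ on the event of the claim, with probability at least $1/2$ we have

$$\max_k|S_k|\le CA,\qquad\max_iU_i\le CA<\Lambda/4.\tag{12}$$

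*Step 3: one gain is easily raised.* Condition on $z$ and on the disorder outside slab $i$. This fixes all $Y_l$ with $l\ne i$. The law of slab $i$ is weighted by $\pi(z)$, which has the form required in Lemma 4. The conditional tail of $U_i$ is therefore $e^{-\Psi_i}$ with $\Psi_i$ convex.

Log-concavity and $\|W_M\|_p\le CA$ give $P(W_M\ge\Lambda+\eta)\le e^{-c\eta/A}P(W_M\ge\Lambda)$. Take $\eta=Cr^3A$, and replace slab $i$ by an independent sample from its unweighted law. Consider the event that its gain from $z_{i-1}$ to $z_i$ is at least $\Lambda$, while all its gains on $G\times G$ are at most $\Lambda+\eta$. By (11) and a union bound, this has probability at least $\frac12e^{-pN^3}$.

On this event the new deficit of $z$ is at most $\Delta+\eta+2D$. Its new selection probability is thus at least $|G|^{-N}e^{-\kappa(\Delta+\eta+2D)}$. The normalizing factor of the conditional law is at most $1$, so

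$$\Psi_i(\Lambda)\le\Xi:=pN^3+\ln2+N\ln|G|+\kappa(\Delta+\eta+2D),\qquad\langle\Xi\rangle\le2pN^3.$$

Let $\chi$ equal $1$ below $\Lambda/4$, equal $0$ above $\Lambda/2$, and be linear in between. Apply (8) conditionally to $\omega_i(Y)\chi(U_i)$, and sum over $i$. Since $\sum_i\omega_i=1$,

$$\Big\langle\sum_i\chi(U_i)\,\partial_i\omega_i\Big\rangle\le\frac{4+2\langle\Xi\rangle}{\Lambda}\le\frac{Cr^{3/2}}A.$$

Lemma 6 with $\mu=cr/A$, together with (12), bounds the left side below by $cr^2/A$. This is a contradiction for large $r$. ∎

*Proof of Proposition 1.* Now $r$ is fixed, and constants may depend on it. Put $Q_n=\max_{m\le n}\|W_m\|_p$. We first prove estimates in terms of $Q_n$, and then show that $Q_n$ is comparable to $\sigma_n$.

By Lemma 7 and (7), Lemma 5 applies for every $j$ and $q\ge p$ with $b=CqA_j$. For $m\le K^j$, the supremum of $|W_m|$ over a pair of balls of radius $\sqrt{K^jA_j}$ thus has an exponential tail on the scale $A_j$. Covering space by such balls gives (b), with $A_j$ and $\sqrt{K^jA_j}$ in place of $\sigma_n$ and $w_n$.

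Let $n\le2K^{j+1}$. Cut a minimal path from $(0,0)$ to $(n,0)$ into at most $2K$ pieces of length at most $K^j$. If $\rho$ is the largest displacement of a cut point, then

$$-A_j\sum_iZ_i\le W_n\le A_j\sum_iZ_i+C\rho\sqrt{A_j/K^j}-\frac{\rho^2}{2n}\le A_j\Big(C+\sum_iZ_i\Big).$$

Hence $A_{j+1}\le CA_j$, and $Q_n$ is comparable to $A_j$ for $K^{j-1}<n\le K^j$. So (b) and the lower bound in (a) hold with $Q$ in place of $\sigma$, where $\alpha=\ln\Gamma/\ln K$.

We next bound the mean by a version of Alexander's method [14]. Let $3h\le n$, $\ b=\sigma_n+Q_h$ and $\beta=c/b$. Partition space into cubes of side $\sqrt{hb}$. By (9), (7) and the bounds just proved, the supremum $X$ of $W_{n-2h}$ over a pair of cubes satisfies $\langle e^{\beta X}\rangle\le Ce^{\beta\langle W_n\rangle}$.

Sum over the sequences of cubes visited at the ends of $l$ consecutive slabs. The elastic weights contribute at most $C(n/h)^{d/2}$ per slab. Independence and Jensen's inequality give

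$$e^{\beta\langle W_{l(n-2h)}\rangle}\le\big[C(n/h)^{d/2}e^{\beta\langle W_n\rangle}\big]^l.$$

Letting $l\to\infty$ shows that the bracket is at least $1$. Together with (7), this yields

$$\|W_n\|_p\le C(\sigma_n+Q_h)\ln(n/h).$$

Suppose $\|W_n\|_p=Q_n$. Take $h=\lfloor n/k\rfloor$ with $k$ a large constant. Since $Q_h\le Ck^{-\alpha}Q_n$, we obtain $\sigma_n\ge cQ_n$. The finitely many $n<k$ are covered by $\sigma_n>0$.

For general $n$, choose $n'\le n$ attaining the maximum in $Q_n$. The gain $W_n$ is at least the sum of independent copies of $W_{n'}$ and $W_{n-n'}$. So (7) gives

$$P(W_n\ge sQ_n)\ge\tfrac12P\big(W_{n'}\ge(s+2)Q_n\big)\ge ce^{-Cs^2}.$$

As $\langle W_n\rangle\le0$, it follows that $cQ_n\le\sigma_n\le Q_n$. This proves (b), (c) and the lower bound in (a).

Finally, cut $[0,n]$ into at most $2n/m$ slabs of length at most $m$, and put $\nu=\sigma_n/\sigma_m$. Resampling a slab changes $W_n$ by at most the change in that slab's gain, evaluated at the cut points of the old or the new minimal path. These points have $L^2$ norm at most $Cw_n$, by Lemma 5. The Efron–Stein inequality and (b) give

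$$\nu\le C\sqrt{n/m}\,\ln(2+\nu n/m).$$

Therefore $\nu\le C(n/m)^{2/3}$. ∎

In summary, the ridges and the valleys of this energy landscape share one scale, up to constant factors, and that scale grows at least as a power of the length. Whenever $\sigma_n$ has an exponent $\theta$, the barrier has the exponent $\psi=\theta>0$. The logarithms of [3–5] do not occur in the true barrier. The proof uses tilt symmetry and Gaussian disorder, so it does not cover the lattice discretization simulated in [4]. It concerns the energy landscape, and leaves aside the entropy of routes at positive temperature.
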